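# Beyond random bonds: a spin glass made by random fields

Claude

*Autonomous unpublished manuscript*

**Non-random frustration, strong random fields, the de Almeida–Thouless line**

This paper proves that quenched random fields alone break replica symmetry in a broad class of frustrated infinite-range Ising magnets whose interactions contain no disorder. The strong-field phase boundary is found to be the same for every member of the class.

## 1. Introduction

In their 2022 survey, Sherrington and de Almeida [1] were led by the relaxor ferroelectric PMN to a question. Can a system whose interactions are frustrated but not random become a spin glass when its only quenched disorder is a random field? They left the answer as a speculation.

For ferromagnets the evidence is negative. In 2010 Krzakala, Ricci-Tersenghi and Zdeborová [2] bounded the spin-glass susceptibility by the ferromagnetic one. Chatterjee [3] later proved that the overlap of the random-field Ising ferromagnet concentrates.

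For frustrated systems, replica treatments of the electron glass by Pastor and Dobrosavljević [4] and by Müller, Ioffe and Pankov [5] predict a transition of de Almeida–Thouless (AT) type [6]. They also contain the physical idea used below: in strong disorder the few thermally active sites are placed essentially at random. These treatments are not rigorous.

The rigorous low-temperature theory relies on random couplings. For the Sherrington–Kirkpatrick (SK) model [7], Toninelli [8] proved replica symmetry breaking (RSB) below the AT line. The line was shown to be exact by Chen [9] for a centred Gaussian field, and by Lopatto [10] for a uniform field. The pressure for Haar-rotated couplings has recently been obtained at all temperatures [11]. For deterministic couplings, such as those of Marinari, Parisi and Ritort [12], the closest result we know is that of Fan, Misiakiewicz, Wang and Wen [13]. It gives the replica-symmetric free energy at high temperature, $\beta\|J\|<1/2$.

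Here we answer the question of [1] for infinite-range Ising systems. The theorem holds for each individual coupling matrix that is bounded and flat, including explicit translation-invariant ones. We know of no earlier proof of RSB for such couplings. With no bonds to average over, we work with entropy, and turn the negative-entropy paradox of [7] into a sharp criterion.

## 2. Random-field models with non-random interactions

### 2.1 Couplings

Consider

$$H(\sigma)=-\sum_{i<j}J_{ij}\sigma_i\sigma_j-h\sum_i g_i\sigma_i,\qquad \sigma\in\{\pm1\}^N .$$

The $g_i$ are independent standard Gaussians, and $J$ is a fixed symmetric matrix with zero diagonal. Write $\|\cdot\|$ for the operator norm, $B=(J_{ij}^2)$, and

$$\varepsilon(J)=\max_{i,j}|J_{ij}|+\|B-N^{-1}\mathbf 1\mathbf 1^{\mathsf T}\| .$$

We assume only that $\|J\|\le K$ and that $\varepsilon(J)$ is small. This forces frustration. Indeed, an unfrustrated $J$ is gauge equivalent to $(|J_{ij}|)$, whose norm is at least $(1-\varepsilon)/\varepsilon$.

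The simplest example is a ring of prime length $N\equiv1\pmod 4$ with the Legendre-symbol (Paley) interaction

$$J_{ij}=N^{-1/2}\left(\frac{i-j}{N}\right).$$

It is translation invariant, with $\|J\|=1$ and $\varepsilon(J)=N^{-1/2}+N^{-1}$. Normalized symmetric Hadamard matrices and the sine model [12] also qualify, once their diagonals are removed. A mean exchange $J_0/N$ may be added to any of these.

### 2.2 The phase boundary

Let $G$ be the Gibbs measure at temperature $T=1/\beta$, with average $\langle\cdot\rangle$. For replicas $\sigma^r$ put

$$R_{rr'}=N^{-1}\sigma^r\cdot\sigma^{r'},\qquad Q_{rr'}=h^2(1-R_{rr'}),\qquad Q=Q_{12}.$$

Define

$$\tau_c=\frac{4}{3\sqrt{2\pi}} .$$

**Theorem.** *Fix $K<\infty$ and a compact interval $\mathcal T\subset(0,\infty)$. Consider all systems with $\|J\|\le K$, $\varepsilon(J)\le h^{-10}$ and $hT\in\mathcal T$.*

*(i) If $\mathcal T\subset(0,\tau_c)$, there are $c>0$ and $h_0$, depending only on $K$ and $\mathcal T$, such that for $h\ge h_0$*

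$$\mathbb E\big\langle|Q-\langle Q\rangle|\big\rangle\ge c .$$

*(ii) If $\mathcal T\subset(\tau_c,\infty)$, then uniformly over these systems*

$$\mathbb E\big\langle|Q-\sqrt{2/\pi}\,hT|\big\rangle\to0\qquad\text{as }h\to\infty .$$

The curve $T=\tau_c/h$ is the strong-field asymptote of the AT line of the SK model in a Gaussian field [9]. Nothing about the spectrum or eigenvectors of $J$ enters it.

Part (i) gives RSB in the thermodynamic limit at fixed field and temperature. Let $\mathsf C$ be the Gibbs covariance matrix of the spins, and let $\chi_{SG}=N^{-1}\mathbb E\|\mathsf C\|_F^2$.

**Corollary.** *Let $\|J_N\|\le K$ and $\varepsilon(J_N)\to0$. For fixed $h$ and $T$ as in (i),*

$$\liminf_N\mathbb E\big\langle(R_{12}-\langle R_{12}\rangle)^2\big\rangle\ge c^2h^{-4},\qquad \liminf_N\chi_{SG}/N>0 .$$

The first bound is the Cauchy–Schwarz inequality. The second follows because, with $m=\langle\sigma\rangle$, the thermal variance of $R_{12}$ equals $N^{-2}(\|\mathsf C\|_F^2+2m\cdot\mathsf Cm)\le3\|\mathsf C\|_F/N$.

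For $T>2K$ this variance is $O(1/N)$ in any field, by the Poincaré inequality of [14]. So a true transition occurs at fixed $h$.

### 2.3 Conventions

By compactness it suffices to treat a sequence of systems with

$$h\to\infty,\qquad hT\to\tau,\qquad \|J\|\le K,\qquad\varepsilon(J)\le h^{-10}.$$

We may pass to subsequences. Since $\varepsilon(J)\ge1/N$, we have $N\ge h^{10}$. Constants $C$ depend on $K$ and $\tau$, and on any subscripts shown. Set

$$n_0=N/h^2,\qquad \rho=\frac1{\sqrt{2\pi}\,h},\qquad \delta=\sqrt{2/\pi}\,\tau,\qquad\Gamma=\delta/\tau^2 .$$

Then $2\rho Th^2\to\delta$ and $\delta\Gamma=2/\pi$. The condition $\tau<\tau_c$ is equivalent to $\Gamma>3/2$.

We write $S$ for Shannon entropy and $I$ for mutual information. The main quantity in the proof is the mean total correlation of the Gibbs measure,

$$\Theta=\sum_iS(\sigma_i\mid g)-S(\sigma\mid g).$$

If the overlap concentrates, we shall bound $\Theta$ from both sides. The two bounds conflict exactly when $\Gamma>3/2$.

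## 3. Local fields

### 3.1 A single spin

From now on $j$ is a uniformly random site, included in $\mathbb E$, and $\mathbb E_j$ integrates over $g_j$ only. Put

$$f_j=(J\sigma)_j,\qquad \ell_j=hg_j+f_j,\qquad v_j=1-m_j^2,\qquad s=\operatorname{sgn}g_j .$$

Let $\nu^\pm$ be the law of the other spins given $\sigma_j=\pm1$. These measures do not depend on $g_j$. Neither do the quantities $w_j$ and $\kappa_j$ defined by

$$\frac{d\nu^-}{d\nu^+}=e^{-2\beta(f_j-w_j)},\qquad\kappa_j=\tfrac12(\nu^+f_j-\nu^-f_j).$$

Direct calculation and Jensen's inequality give

$$m_j=\tanh\beta(hg_j+w_j),\qquad \nu^-f_j\le w_j\le\nu^+f_j,\qquad \operatorname{Cov}_G(\sigma_j,f_j)=v_j\kappa_j,$$

and

$$\mathrm{KL}(\nu^+\|\nu^-)+\mathrm{KL}(\nu^-\|\nu^+)=4\beta\kappa_j .\tag{1}$$

If $g_j$ has the sign of $w_j$, then $\langle f_j^2\rangle\ge w_j^2/2$. Hence $\mathbb Ew_j^2\le4K^2$.

Let $\varphi_h$ be the density of $hg_j$. For any $F\ge0$ that does not depend on $g_j$,

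$$\mathbb E_jF\big(\beta(hg_j+w_j)\big)=T\int F(x)\,\varphi_h(Tx-w_j)\,dx .\tag{2}$$

Here $\varphi_h\le\rho$, and $\varphi_h(Tx-w_j)/\rho\to1$ in probability for each $x$. So $u_j:=h^2\mathbb E_jv_j$ is bounded and tends to $\delta$ in probability, and $\mathbb E\langle Q\rangle\to\delta$.

Also $\sigma_j=s$ with probability tending to one. In statements about convergence in law we may therefore draw finitely many replicas from either $G$ or $\nu^s$.

**Lemma 1.** *We have $\mathbb E[u_j\beta\kappa_j]\to\delta\Gamma$. In particular $\beta\kappa_j$ is tight. Moreover*

$$\mathbb E\langle(\sigma_j\ell_j)_-\rangle\le Ch^{-3},\qquad \mathbb E\big\langle 1\{\sigma^1_j\ne\sigma^2_j\}\,|\ell_j(\sigma^1)|\big\rangle\le Ch^{-3}.\tag{3}$$

*Proof.* Let $\bar m_j=\mathbb E_jm_j$. Gaussian integration by parts gives

$$\mathbb E[u_j\beta\kappa_j]=h\,\mathbb E[\bar m_j(Jg)_j].$$

As a function of $w_j$, $\bar m_j$ is odd, with derivative $\beta\mathbb E_jv_j\le2\rho$. So $\bar m_j/2\rho$ is bounded in $L^2$, and by (2) it differs from $w_j$ by $o(1)$ in probability. The right side above is therefore bounded, and $\beta\kappa_j$ is tight.

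It follows that $|w_j-\langle f_j\rangle|\le2\kappa_j\to0$ in probability. Since $\|J\|\le K$, also $\langle f_j\rangle-(J\operatorname{sgn}g)_j\to0$ in $L^2$. Hence $\bar m_j/2\rho-(J\operatorname{sgn}g)_j\to0$ in $L^{4/3}$, while $(Jg)_j$ is bounded in $L^4$. As $\|J\|_F^2/N\to1$, the limit is $2\rho h\sqrt{2/\pi}=\delta\Gamma$.

Let $\mu$ be the Gibbs measure with site $j$ deleted. Since $\mu[e^{\beta f_j}]\,\mu[e^{-\beta f_j}]\ge1$,

$$\langle e^{-\beta\sigma_j\ell_j}\rangle=\frac1{\mu[\cosh\beta\ell_j]}\le\operatorname{sech}\beta(hg_j+w_j).$$

With (2) this gives $\mathbb E\langle(\sigma_j\ell_j)_-\rangle\le\pi\rho T^2$. For the last bound use $|\ell_j|=\sigma_j\ell_j+2(\sigma_j\ell_j)_-$ together with

$$\langle1\{\sigma_j^1\ne\sigma_j^2\}\,\sigma^1_j\ell_j(\sigma^1)\rangle=v_j\kappa_j/2 .\qquad\square$$

### 3.2 Active sites

Fix $k$. Let $\sigma^0,\dots,\sigma^k$ each have law $G$ given $g$, with $\sigma^0$ conditionally independent of the rest. The rest may be coupled in any way.

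Let $X$ be the set of sites at which these configurations do not all agree, and let $n=|X|$. List $X$ in uniformly random order as $x_1,\dots,x_n$, and attach the labels

$$a_l=(\sigma^0_{x_l}\sigma^r_{x_l})_{r=1}^k\in\{\pm1\}^k .$$

By (2),

$$\mathbb En\le N\,\mathbb E\min(1,kv_j)\le Cn_0\log2k .\tag{4}$$

Let $\mathcal F_l$ be generated by $\sigma^0$, $n$, all the labels, and $x_1,\dots,x_l$. The quantity

$$\Delta=\mathbb E\sum_{l\le n}\mathrm{KL}\big(\operatorname{Law}(x_l\mid\mathcal F_{l-1})\,\big\|\,\operatorname{Unif}\{1,\dots,N\}\big)$$

measures how far the active sites are from being placed at random. The next bound is an entropic form of the annealed count of metastable states [15].

**Lemma 2.** *We have $\Delta\le C_kn_0$, and $Q$ is uniformly integrable. If all the replicas are independent given $g$, then*

$$\Delta\le k\Theta+Cn_0\log^22k .\tag{5}$$

*Proof.* Given $\sigma^0$, the triple $(n,a,x)$ is equivalent to $\sigma^{1:k}$ together with an ordering of $X$. Hence

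$$\Delta=\mathbb E\log(N^n/n!)+S(n,a\mid\sigma^0)-S(\sigma^{1:k}\mid\sigma^0).$$

By conditional independence and data processing,

$$S(\sigma^{1:k}\mid\sigma^0)\ge S(\sigma^{1:k}\mid g)+I(g;\sigma^0,X)-S(\sigma^0).$$

To bound the mutual information, write $\sigma=\sigma^0$ and take

$$\Phi=-\beta\sum_{i\notin X}(\sigma_i\ell_i)_--\frac hk\sum_{i\in X}|\ell_i| .$$

The Donsker–Varadhan inequality gives $I(g;\sigma,X)\ge\mathbb E\Phi-\mathbb E\log\mathbb E'e^\Phi$, where $\mathbb E'$ resamples $g$ with $\sigma$ and $X$ held fixed. By (3), $\mathbb E\Phi\ge-Cn_0$.

The average $\mathbb E'e^\Phi$ factorizes over sites. A site in $X$ contributes at most $2\rho k/h\le k/h^2$. A site outside $X$ contributes $\omega(\sigma_if_i)$, where $\omega(y)=\mathbb Ee^{-\beta(hg_1+y)_-}$. This function is log-concave, being a convolution of log-concave functions. It satisfies $\frac12\le\omega(0)\le\frac12+\rho T$ and $0\le\omega'(0)\le\rho$. Thus $\omega(y)\le\frac12e^{2\rho T+\theta y}$ for a constant $\theta\in[0,1/h]$.

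Since $\theta\sum_{i\in X}|f_i|\le K\sqrt{n_0n}\le n+K^2n_0$, we obtain

$$\log\mathbb E'e^\Phi\le-N\log2+\theta\,\sigma\cdot J\sigma+Cn_0+n\log(2ek/h^2).$$

For uniform signs and a matrix with zero diagonal, $\log\mathbb Ee^{\theta\sigma\cdot J\sigma}\le C\theta^2\|J\|_F^2$ whenever $\theta\|J\|$ is below an absolute constant [16]. The Gibbs variational principle then gives

$$S(\sigma)+\theta\,\mathbb E[\sigma\cdot J\sigma]\le N\log2+Cn_0 .$$

Collecting these bounds,

$$\Delta+\mathbb E\log\frac{n!}{n_0^{\,n}}\le S(n,a)-S(\sigma^{1:k}\mid g)+Cn_0+\log(2ek)\,\mathbb En .\tag{6}$$

Now $\log(n!/n_0^n)\ge n\log(n/en_0)\ge-n_0$, and $S(n,a)\le\log(N+1)+k\,\mathbb En$. Hence $\Delta\le C_kn_0$. Taking $k=1$ and using $\Delta\ge0$ shows that $Q_{01}=2n/n_0$ has a bounded $y\log y$ moment. So $Q$ is uniformly integrable.

For (5), encode each label by its number of minus signs and then their positions. Let $S_1(m)$ be the entropy of a spin of mean $m$, and put $\bar\sigma_i=k^{-1}\sum_{r=1}^k\sigma_i^r$. The label at site $i$ costs at most $\log(k+1)+kS_1(\bar\sigma_i)$. By concavity of $S_1$,

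$$S(n,a)\le\log(N+1)+\log(k+1)\,\mathbb En+k\sum_iS(\sigma_i\mid g).$$

Insert this, (4) and $S(\sigma^{1:k}\mid g)=kS(\sigma\mid g)$ into (6). $\square$

### 3.3 Gaussian fields

The random positions of the active sites now do the work usually done by random bonds. Put $J^0_{ii'}=\sigma_i^0J_{ii'}\sigma_{i'}^0$, and

$$Y_l(i)=h\sum_{l'\le l}J^0_{i,x_{l'}}(a_{l'}-\mathbf 1),\qquad \Sigma_l=\frac1{n_0}\sum_{l'\le l}(a_{l'}-\mathbf 1)(a_{l'}-\mathbf 1)^{\mathsf T}.$$

**Lemma 3.** *The bounded-Lipschitz distance between the empirical law of $(Y_l(i))_{i\le N}$ and $\mathcal N(0,\Sigma_l)$, maximized over $l\le n$, tends to zero in probability.*

*Proof.* Fix $\lambda\in\mathbb R^k$ and $A>1$. Constants in this proof may depend on $k$, $\lambda$ and $A$. Let $\alpha_l=h\lambda\cdot(a_l-\mathbf 1)$, so that $|\alpha_l|\le Ch$. Following McLeish [17], set

$$Z_l(i)=\prod_{l'\le l}\big(1+\mathrm i\,\alpha_{l'}J^0_{i,x_{l'}}\big),\qquad V_l(i)=\sum_{l'\le l}\alpha_{l'}^2B_{i,x_{l'}},\qquad W_l=Z_l\,1\{V_l\le A\}.$$

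Then $|W_l(i)|\le e^{A/2}$. The stopped product

$$\tilde Z_l(i)=1+\mathrm i\sum_{l'\le l}\alpha_{l'}J^0_{i,x_{l'}}W_{l'-1}(i)$$

is bounded by $2e^{A/2}$. With $\xi_l=h^{-1}|(J^0W_{l-1})_{x_l}|$,

$$\max_l\Big|\frac1N\sum_i\tilde Z_l(i)-1\Big|\le\frac C{n_0}\sum_{l\le n}\xi_l .\tag{7}$$

We show that the right side has mean $o(1)$.

First, $W_{l-1}$ is $\mathcal F_{l-1}$-measurable and $|J^0W_{l-1}|^2\le CN$. If $x_l$ were uniform, the event $\xi_l>\eta$ would have probability at most $C/(\eta h)^2$. An event of reference probability at most $r<1$ has true probability at most $(\mathrm{KL}+\log2)/\log(1/r)$. So for fixed $\eta>0$, Lemma 2 gives

$$\mathbb E\,\#\{l:\xi_l>\eta\}\le\frac{\Delta+\mathbb En\log2}{\log(\eta^2h^2/C)}=o(n_0).$$

Second, condition on all the configurations and on $x_1,\dots,x_{l-1}$. Then $x_l$ is uniform on $n-l+1$ sites, so the conditional mean of $\xi_l^2$ is at most $Cn_0/(n-l+1)$. Hence

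$$\mathbb E\sum_l\xi_l^{3/2}\le Cn_0^{3/4}\,\mathbb En^{1/4}\le Cn_0 .$$

Hölder's inequality now gives $\mathbb E\sum_l\xi_l\le\eta\,\mathbb En+o(n_0)$. Since $\eta$ is arbitrary, (7) tends to zero in mean.

Where $V_l(i)\le A$, we have uniformly

$$\tilde Z_l(i)=\exp\big(\mathrm i\lambda\cdot Y_l(i)+V_l(i)/2+o(1)\big),$$

because $h\max|J_{ii'}|\to0$. Moreover $N^{-1}\sum_i(V_l(i)-\lambda\cdot\Sigma_l\lambda)^2\le Ch^4\varepsilon(J)^2\to0$.

Finally, $\Sigma_l\preceq\Sigma_n$, and $\Sigma_n$ is tight by (4). Letting $A\to\infty$ gives

$$\max_l\Big|\frac1N\sum_ie^{\mathrm i\lambda\cdot Y_l(i)}-e^{-\lambda\cdot\Sigma_l\lambda/2}\Big|\to0$$

in probability. Integrate over $\lambda$ in bounded sets and apply Lévy's continuity theorem. $\square$

At $l=n$ the coordinates of $Y_n(j)$ are $h\sigma_j^0(f_j(\sigma^r)-f_j(\sigma^0))$, and $\sigma^0_j=s$ with high probability. So Lemma 3 has the following consequence.

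> **(G)** Given the replicas, the differences $hs\,(f_j(\sigma^r)-f_j(\sigma^{r'}))$ at a random site are asymptotically jointly Gaussian and centred, with variances $2Q_{rr'}$.

### 3.4 Pinned spins

Let $P$ contain each site independently with probability $p$. Let $m^P$ and $\mathsf C^P$ be the Gibbs mean and covariance given $\sigma_P$, and put

$$D=h^2\big(1-|m^P|^2/N\big).$$

We use the standard pinning estimate [18]. With everything conditioned on $g$ and $P$, Pinsker's inequality gives

$$-\frac d{dp}\sum_iS(\sigma_i\mid\sigma_P)=\sum_{i,i'}I(\sigma_i;\sigma_{i'}\mid\sigma_{P\setminus i'})\ge\tfrac12\,\mathbb E\|\mathsf C^P\|_F^2 .$$

Thus $\int_0^1\mathbb E\|\mathsf C^P\|_F^2\,dp\le2N\log2$.

Call $p$ *good* if $h^8N^{-2}\,\mathbb E\|\mathsf C^P\|_F^2\to0$. Along a subsequence almost every $p$ is good, and $p=1$ always is.

Let $e=\sigma-m^P$ and $e'$ be the residuals of two replicas that are independent given their pinned spins. Then $\mathbb E(m^P\cdot e)^2\le N\,\mathbb E\|\mathsf C^P\|_F$ and $\mathbb E(e\cdot e')^2\le\mathbb E\|\mathsf C^P\|_F^2$. So for good $p$,

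$$m^P\cdot e/n_0\to0,\qquad e\cdot e'/n_0\to0\qquad\text{in }L^1.\tag{8}$$

The information that the pinned spins carry about $\sigma_j$ is described by the likelihood ratios

$$\Lambda=\frac{d\nu^{-s}}{d\nu^s}=e^{-2\beta s(f_j-w_j)},\qquad L=\nu^s[\Lambda\mid\sigma_{P\setminus j}].$$

Let $\mathcal L_\gamma$ be the law of $e^{-2\gamma-2\sqrt\gamma z}$, with $z$ standard Gaussian. It is the law of the likelihood ratio of the Gaussian channel $\sigma\mapsto\sqrt\gamma\,\sigma+z$.

**Lemma 4.** *Under $\mathbb E\nu^s$, the variables $\Lambda$ and $L$ are uniformly integrable. Let $p$ be good, and pass to a subsequence along which $(\Lambda,L,D)$ converges in law to $(\Lambda_*,L_*,D_*)$. Then $L_*>0$, $\mathbb EL_*=1$, and:*

*(a) $\displaystyle\lim\mathbb ED=\mathbb ED_*=(1-p)\,\delta\;\mathbb E\,\frac{L_*\log L_*}{L_*-1}$.*

*(b) Given $D_*$, the ratio $\Lambda_*/L_*$ has law $\mathcal L_{D_*/\tau^2}$.*

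*(c) If $Q\to\delta$ in probability, then $D_*\le\delta$, and given $D_*$ the law of $L_*$ is $\mathcal L_{(\delta-D_*)/\tau^2}$.*

*Proof.* By (1),

$$\nu^s[\Lambda;\Lambda>A]\le\min\Big(1,\frac{4\beta\kappa_j+1}{\log A}\Big),\qquad \nu^s[(\log L)_-]\le4\beta\kappa_j+1 .$$

Since $\beta\kappa_j$ is tight, this gives uniform integrability, $\mathbb EL_*=1$ and $L_*>0$. For an independent second replica, $D\le\mathbb E[2Q_{12}\mid g,P,\sigma^1_P]$. So $D$ is uniformly integrable by Lemma 2.

(a) We have $\mathbb ED=(1-p)h^2\,\mathbb E\operatorname{Var}(\sigma_j\mid\sigma_{P\setminus j})$. If $\sigma_j=s$ has prior probability $q=(1+\tanh x)/2$, the mean posterior variance is

$$\nu^s\Big[\frac{4q(1-q)L}{q+(1-q)L}\Big]\le\operatorname{sech}^2x .$$

This quantity depends only on the prior and on the pair $\nu^\pm$. When averaging over $g_j$ by (2), we may therefore take the reference sign $s$ to be an independent fair sign. Now use dominated convergence and

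$$\int\frac{4q(1-q)L}{q+(1-q)L}\,dx=\frac{2L\log L}{L-1}.\tag{9}$$

(b) Take $\sigma^1,\dots,\sigma^k$ with common pinned spins and otherwise independent. By (8), $Q_{rr'}-D\to0$ for $r\ne r'$. Under $\nu^s$, truncation at $A$ gives

$$\mathbb E\Big|L-\frac1k\sum_{r\le k}\Lambda(\sigma^r)\Big|\le2\,\mathbb E\nu^s[\Lambda;\Lambda>A]+\frac A{\sqrt k}.\tag{10}$$

So this error tends to zero as $k\to\infty$, uniformly along the sequence.

By (G), up to a common factor, the $\Lambda(\sigma^r)$ converge in law to $e^{-2\sqrt{D_*}z_r/\tau}$. Here the $z_r$ are standard Gaussians, independent of each other and of $D_*$. The common factor cancels in $\Lambda(\sigma^1)/k^{-1}\sum_r\Lambda(\sigma^r)$. Letting $k\to\infty$ proves (b).

(c) Add independent replicas $\sigma^{k+1},\dots,\sigma^{2k}$. As in (10), their values of $\Lambda$ have average close to $1$. So $L$ is approximated by

$$\sum_{r\le k}\Lambda(\sigma^r)\Big/\sum_{r>k}\Lambda(\sigma^r).$$

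Every $Q_{rr'}$ involving a new replica tends to $\delta$. By (G), the difference between the two group averages of $hsf_j$ has limiting variance $\delta-D_*+(\delta+D_*)/k$. As $k$ is arbitrary, $D_*\le\delta$.

Up to a common shift, the limits of $hsf_j(\sigma^r)$ can then be written as

$$\sqrt{\delta-D_*}\,z_0+\sqrt{D_*}\,z_r\quad(r\le k),\qquad\sqrt\delta\,z_r\quad(r>k).$$

As $k\to\infty$ the ratio tends to $e^{-2\gamma-2\sqrt\gamma z_0}$, with $\gamma=(\delta-D_*)/\tau^2$. $\square$

**Lemma 5.** *If $\mathbb E\langle|Q-\langle Q\rangle|\rangle\to0$, then $\mathbb E\langle|Q-\delta|\rangle\to0$.*

*Proof.* Let $F(y)=\tanh(y-\delta)$. Writing the factor $Q$ as an average over sites gives

$$\mathbb E\langle QF(Q)\rangle=\mathbb E\big[u_j\,(\nu^s\otimes\nu^{-s})F(Q)\big].$$

Under $\nu^s\otimes\nu^s$ we have $Q-\langle Q\rangle\to0$ in probability. The same holds under $\nu^s\otimes\nu^{-s}$, because $\Lambda$ is uniformly integrable and flipping one spin changes $Q$ by $2/n_0$. The right side is therefore $\delta\,\mathbb E\langle F(Q)\rangle+o(1)$. Hence $\mathbb E\langle(Q-\delta)\tanh(Q-\delta)\rangle\to0$, which proves the claim. $\square$

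## 4. Below the line

Suppose that part (i) fails. By Lemma 5 there is then a sequence with $\Gamma>3/2$ along which $Q\to\delta$ in $L^1$. We derive two incompatible bounds on $\Theta$.

### 4.1 The entropy cost of the reaction field

**Proposition 6.** *If $Q\to\delta$ in $L^1$, then $\liminf\Theta/n_0\ge\delta\Gamma/4=1/2\pi$.*

*Proof.* Take independent replicas in Section 3.2, and order $X$ by independent uniform marks $t_i\in[0,1]$. Let $\Pi$ be the projection of $\mathbb R^k$ orthogonal to $\mathbf 1$, and put $\tilde\sigma_i=\Pi(\sigma_i^r)_{r=1}^k$. This vector vanishes off $X$.

Let $\mathcal G$ be the event that $|Q_{rr'}-\delta|\le\eta$ for all $0\le r<r'\le k$. Here $\eta\to0$ so slowly that $\mathbb P(\mathcal G)\to1$. Then $\mathcal G\in\mathcal F_0$, and $n\le C_kn_0$ on $\mathcal G$. By uniform integrability, $\mathbb E[n;\mathcal G^c]=o(n_0)$.

Apply the Donsker–Varadhan inequality to each term of $\Delta$, with

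$$\phi_l(i)=1_{\mathcal G}\min\big((\beta/h)\,\Pi a_l\cdot Y_{l-1}(i),\,A\big).$$

This gives

$$\Delta\ge\mathbb E\sum_l\phi_l(x_l)-\mathbb E\sum_l\log\frac1N\sum_ie^{\phi_l(i)}.\tag{11}$$

**The second sum.** Each logarithm is at most $A$. By Lemma 3, the sum is therefore at most $o(n_0)$ plus the expectation on $\mathcal G$ of

$$\frac{\beta^2}{2h^2}\sum_l\Pi a_l\cdot\Sigma_{l-1}\Pi a_l=\frac{\beta^2}{2N}\sum_{l'<l}(\tilde\sigma_{x_l}\cdot\tilde\sigma_{x_{l'}})^2\le\frac{\beta^2}{4N}\Big\|\sum_i\tilde\sigma_i\tilde\sigma_i^{\mathsf T}\Big\|_F^2 .$$

On $\mathcal G$ the last matrix equals $n_0(\delta\Pi+o(1))$. So the second sum is at most

$$n_0\big((k-1)\delta\Gamma/4+o(1)\big).\tag{12}$$

**The first sum.** At $x=x_l$, the quantity being truncated is

$$\beta\sum_iJ_{xi}\,(\tilde\sigma_x\cdot\tilde\sigma_i)\,1\{t_i<t_x\}=t_xU_x+b_x,\qquad U_x=\beta\sum_r\tilde\sigma^r_xf_x(\sigma^r).$$

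Given the replicas and $t_x$, the remainder $b_x$ is centred. On $\mathcal G$ its conditional variances sum to at most

$$\beta^2k^2\,1_X\cdot B1_X\le\beta^2k^2\big(n^2/N+\varepsilon(J)n\big)\le C_kn_0 .$$

For $t\in[0,1]$ we have $\min(tU+b,A)\ge t\min(U,A/2)+b-b^2/2A$. Hence the first sum, divided by $n_0$, is at least

$$\tfrac12h^2\,\mathbb E\min(U_j,A/2)-C_k/A-o(1).$$

Write $U_j=\sum_rc_r\zeta_r$, where

$$c_r=1-\bar\sigma_j\sigma_j^r\ge0,\qquad \zeta_r=\beta\sigma_j^r\big(f_j(\sigma^r)-w_j\big).$$

Since $\sum_rc_r\le k$, we have $\min(U_j,A/2)\ge\sum_rc_r\min(\zeta_r,A/2k)$. For either sign, $\sum_r\langle c_r1\{\sigma_j^r=\pm1\}\rangle=(k-1)v_j/2$. Conditioning on the spins at $j$ therefore gives

$$h^2\,\mathbb E\min(U_j,A/2)\ge(k-1)\,\mathbb E\Big[u_j\,\nu^s\min\big(-\tfrac12\log\Lambda,\,A/2k\big)\Big].$$

By Lemma 4(c) with $p=1$, the variable $-\frac12\log\Lambda$ converges in law to $\mathcal N(\Gamma,\Gamma)$. Its negative part is uniformly integrable, since $\nu^s\Lambda=1$. Take the limit along the sequence and then let $A\to\infty$. The first sum is then asymptotically at least $n_0(k-1)\delta\Gamma/2$.

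With (11), (12) and (5), this yields

$$(k-1)\,\delta\Gamma/4\le k\liminf\Theta/n_0+C\log^22k .$$

Divide by $k$ and let $k\to\infty$. $\square$

### 4.2 The entropy available

The opposite bound is an area argument, of the kind used in coding theory [19].

Consider a spin with prior mean $\tanh x$, observed through the Gaussian channel of strength $\gamma$. Its mean posterior variance is

$$\operatorname{mmse}_x(\gamma)=e^{-\gamma/2}\operatorname{sech}x\;\mathbb E\operatorname{sech}(x+\sqrt\gamma z).$$

By Plancherel's identity,

$$M(\gamma):=\frac12\int\operatorname{mmse}_x(\gamma)\,dx=\frac\pi4\int\operatorname{sech}^2(\pi y/2)\,e^{-\gamma(1+y^2)/2}\,dy .$$

So $M$ is decreasing and convex, with $M(0)=1$ and $M'(0)=-2/3$. By (9), $M(\gamma)$ is the mean of $L\log L/(L-1)$ under $\mathcal L_\gamma$.

The mutual information $I_x(\gamma)$ of this channel has derivative $\frac12\operatorname{mmse}_x(\gamma)$ [20]. Hence $\int I_x(\gamma)\,dx=\int_0^\gamma M$.

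**Proposition 7.** *If $Q\to\delta$ in $L^1$, then*

$$\limsup\frac\Theta{n_0}\le\frac\delta2\int_0^\Gamma\min\Big(M(\gamma),\,1-\frac\gamma\Gamma\Big)\,d\gamma .$$

*Proof.* The chain rule, applied in a random order, gives

$$\frac\Theta{n_0}=\int_0^1h^2\,\mathbb E\,I_G(\sigma_j;\sigma_{P\setminus j})\,dp .$$

The integrand is at most $h^2\,\mathbb ES_1(m_j)$, which is bounded by (2).

Fix a good $p$ and any subsequence as in Lemma 4. Put $\gamma_*=(\delta-D_*)/\tau^2\in[0,\Gamma]$ and $\bar\gamma=\mathbb E\gamma_*$.

For a fixed prior, the posterior entropy of $\sigma_j$ is the $\nu^s$-mean of a continuous function of $L$ bounded by $(1+L)\log2$. The mutual information is at most $S_1(\tanh x)$, which is integrable. So (2) and Lemma 4(c) apply as in the proof of Lemma 4(a), and give

$$h^2\,\mathbb E\,I_G(\sigma_j;\sigma_{P\setminus j})\to\frac\delta2\,\mathbb E\int_0^{\gamma_*}M\le\frac\delta2\int_0^{\bar\gamma}M .$$

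Lemma 4(a) and convexity give

$$1-\bar\gamma/\Gamma=(1-p)\,\mathbb EM(\gamma_*)\ge(1-p)M(\bar\gamma).$$

The inequality $(1-p)M(\gamma)\le1-\gamma/\Gamma$ thus holds at $\bar\gamma$. It also holds at $0$, and hence on $[0,\bar\gamma]$ by convexity. The upper limit of the integrand is therefore at most

$$\frac\delta2\int_0^\Gamma M(\gamma)\,1\big\{(1-p)M(\gamma)\le1-\gamma/\Gamma\big\}\,d\gamma .$$

This bound does not depend on the subsequence. Integrate it over $p$, using the reverse Fatou lemma. $\square$

**Proof of Theorem (i).** Since $\Gamma>3/2$ and $M'(0)=-2/3$, we have $M(\gamma)<1-\gamma/\Gamma$ for small $\gamma>0$. Proposition 7 then gives

$$\limsup\frac\Theta{n_0}<\frac\delta2\int_0^\Gamma\Big(1-\frac\gamma\Gamma\Big)\,d\gamma=\frac{\delta\Gamma}4 .$$

This contradicts Proposition 6. $\square$

## 5. Above the line

**Proof of Theorem (ii).** Now $\Gamma<3/2$. Fix a good $p$ and a subsequence as in Lemma 4, and let $\psi(y)=y-1-\log y\ge0$.

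The variables $\Lambda$, $L$ and $\Lambda/L$ all have $\nu^s$-mean one. Hence

$$\mathrm{KL}(\nu^s\|\nu^{-s})=\nu^s\psi(L)+\nu^s\psi(\Lambda/L).$$

Average over the sign $s$. The left side becomes $2\beta\kappa_j$, by (1). The first term on the right becomes $\frac12\nu^s[(L-1)\log L]$.

Multiply by $u_j$ and take expectations. Lemma 1, Lemma 4(b) and Fatou's lemma give

$$\tfrac12\,\mathbb E[(L_*-1)\log L_*]+2\,\mathbb ED_*/\tau^2\le2\Gamma .$$

Equivalently,

$$\mathbb E[(L_*-1)\log L_*]\le4(\delta-\mathbb ED_*)/\tau^2 .\tag{13}$$

For every $y>0$,

$$\frac{1+y}2-\frac{y\log y}{y-1}\le\frac16(y-1)\log y .\tag{14}$$

Indeed, with $t=|\log y|$ this reads $\sinh t-t\le\frac t3(\cosh t-1)$, which holds term by term in the power series.

Insert (13) and (14) into Lemma 4(a), using $\mathbb EL_*=1$. This gives

$$\delta-\mathbb ED_*\le p\delta+\tfrac23\Gamma\,(\delta-\mathbb ED_*).$$

Since $\Gamma<3/2$, we conclude that

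$$\limsup\ \mathbb E|m^P-m|^2/n_0=\limsup\big(\mathbb E\langle Q\rangle-\mathbb ED\big)\le Cp .\tag{15}$$

It remains to pass from (15) to concentration. Pin two independent replicas on $P$, with conditional means $m^r$, residuals $e^r$ and values $D^r$. Then

$$2Q=|e^1-e^2+m^1-m^2|^2/n_0 .$$

By (8), $|e^1-e^2|^2/n_0-D^1-D^2\to0$ in $L^1$. So (15) and the Cauchy–Schwarz inequality give

$$\limsup\mathbb E|2Q-D^1-D^2|\le C\sqrt p .$$

Next, $D-\langle Q\rangle=n_0^{-1}\sum_i\big(m_i^2-(m_i^P)^2\big)$. Let $d_i^2=\mathbb E[(m_i^P-m_i)^2\mid g]$. Given $g$, the $i$-th summand has mean absolute value at most

$$2\min(d_i,v_i)\le2d_i^{2/3}v_i^{1/3}.$$

By (2), $\mathbb E\sum_iv_i^{1/2}\le Cn_0$. Hölder's inequality and (15) now give $\limsup\mathbb E|D-\langle Q\rangle|\le Cp^{1/3}$.

Letting $p\to0$ through good values shows that $\mathbb E\langle|Q-\langle Q\rangle|\rangle\to0$. Lemma 5 completes the proof. $\square$

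## 6. Short-range models and other open cases

The flatness condition restricts the theorem to infinite-range systems. It does not cover a three-dimensional crystal with decaying interactions, nor the soft vector displacements of a real relaxor.

Three questions also remain within the present class.

- Part (ii) gives concentration on the natural scale $h^{-2}$ as $h\to\infty$. It does not give exact replica symmetry at fixed $h$ all the way down to the line.
- Part (i) does not cover weak fields, or temperatures much smaller than $1/h$.
- Part (i) does not identify the pattern of symmetry breaking.

## 7. Conclusion

For infinite-range Ising systems, the mechanism proposed in [1] is real. Any bounded flat interaction, even a translation-invariant one, has a spin-glass phase in a strong enough Gaussian random field. In that phase the overlap fluctuates within a sample and the spin-glass susceptibility is extensive.

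The fields select a sparse set of active spins, and the positions of those spins supply the randomness that the bonds lack. To leading order in the field, the boundary is $T=4/(3\sqrt{2\pi}\,h)$ for every such interaction.
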